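\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}

\title[Extensions of spacetime Bartnik data]{Extensions of general spacetime Bartnik data and a counterexample to Bartnik's extension conjecture}
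\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct admissible extensions of untrapped Bartnik data $(\Sbb^2,\gamma,H,P,\omega)$, with $H$ and $P$ non-constant and $\omega$ non-zero, assuming only that the principal eigenvalue of an operator determined by $\gamma$ and $\omega$ is non-negative. The Bartnik mass of such data is at most half the area radius. We also sharpen the estimates of McCormick and Wolff in terms of the Hawking mass.

The spectral hypothesis cannot be omitted. We exhibit a ball of positive scalar curvature with strictly mean convex boundary, all of whose asymptotically flat extensions to $\R^3$ with non-negative scalar curvature contain a minimal surface enclosing it. This disproves Bartnik's extension conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A sphere $\Sigma$ in an initial data set $(M,g,K)$ inherits \emph{Bartnik data} $D=(\Sigma,\gamma,H,P,\omega)$. Here $\gamma$ is the induced metric, $H$ is the mean curvature with respect to a unit normal $\nu$, $P=\tr_\Sigma K$, and $\omega=K(\nu,\cdot)|_{T\Sigma}$. The Bartnik mass $\m_B(D)$ \cite{B89} is the infimum of the ADM mass over asymptotically flat extensions of $D$ that satisfy the dominant energy condition (DEC) and do not hide $\Sigma$ behind a horizon. The first question about this definition is whether any such extension exists. In time-symmetry, Bartnik conjectured that one does whenever the data bounds a ball of non-negative scalar curvature and $H>0$; see \cite[Problem 1]{B02} and \cite[Conjecture I]{AJ}.

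Many existence results rest on the collars of Mantoulidis and Schoen \cite{MS}, who treated $H=0$. In time-symmetry these were adapted to $H>0$ in \cite{CCMM,CM}, among others. Recently Chau and Han \cite{CH} obtained extensions for every $H>0$ when $-\Delta+\cK\ge0$, where $\cK$ is the Gauss curvature. Outside of time-symmetry, Lin \cite{Lin} treated marginally outer trapped surfaces (MOTS) under a stability condition. McCormick and Wolff \cite{MW} treated data with $\cK>0$, $\omega=0$ and constants $H\ge|P|>0$, under a sign condition on the Hawking mass and a smallness condition on $H$.

Our first result removes the constancy, smallness and Hawking mass conditions, and replaces $\cK>0$ and $\omega=0$ by one spectral condition. Let $r_o$ be the area radius of $\gamma$, and let $\lambda(\gamma,\omega)$ be the common principal eigenvalue of the mutually adjoint operators
\begin{equation}\label{eq-L}
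L_\pm u=-\Delta u\pm2\langle\omega,du\rangle+\left(\cK\pm\dive\omega-|\omega|^2\right)u .
\end{equation}
These are the parts of the MOTS stability operators \cite{AMS} that depend only on $\gamma$ and $\omega$.

\begin{introthm}\label{thm-A}
Let $D$ be Bartnik data with $H>0$ and $H\ge|P|$, and let $\lambda=\lambda(\gamma,\omega)$.
\begin{enumerate}
\item[(i)] Suppose that $\lambda>0$, or that $\lambda=0$ and $H>|P|$. Then $D$ has an admissible extension of any mass $m>r_o/2$, which is Schwarzschild outside a compact set and whose interior is foliated by strictly untrapped spheres. In particular $\m_B(D)\le r_o/2$.
\item[(ii)] Suppose that $\lambda<0$ and $H\equiv|P|$. Then $D$ has no admissible extension.
\end{enumerate}
\end{introthm}

If $\cK>0$ and $\omega=0$ then $\lambda>0$, so part (i) applies to all of the data considered in \cite{MW}. For nearly round data we can do better than $r_o/2$. When $H>|P|$, write
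\[
\cH=\sqrt{H^2-P^2},\qquad \omega_\cH=\omega-d\operatorname{artanh}(P/H).
\]
The constants $\alpha\ge0$ and $0<\beta\le1$ below are the measures of roundness used in \cite{MW}, and are recalled in Section \ref{sec-estimate}.

\begin{introthm}\label{thm-B}
Let $D$ be Bartnik data with $\cK>0$, $H>|P|$ and $k:=\frac{r_o}2\min_\Sigma(\cH-|\omega_\cH|)>0$. Then for every $\kappa\in[0,\sqrt\beta)$,
\[
\m_B(D)\le\frac{r_o}{2}\max\left\{0,\ 1-k^2+(1-\kappa^2)(e^{x}-1)\right\},
\]
where $x=\max\{k,\kappa\}\sqrt{\alpha/(2\beta-2\kappa^2)}$.
\end{introthm}

For constant $H$ and $P$ and $\omega=0$, this improves both mass estimates of \cite{MW} and needs neither their smallness conditions nor their condition $R_\gamma>\frac32\cH^2$; see Remark \ref{rem-compare}.

Part (ii) of Theorem \ref{thm-A} concerns marginally trapped data only, and one might hope that strictly untrapped data can always be extended. In time-symmetry this is Bartnik's conjecture, and we show that it is false.

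\begin{introthm}\label{thm-C}
There are a metric $\gamma$ on $\Sbb^2$ and a constant $\eps>0$ with the following properties.
\begin{enumerate}
\item[(i)] The closed $3$-ball has a metric of positive scalar curvature whose boundary has induced metric $\gamma$ and constant mean curvature $\eps$.
\item[(ii)] Let $g$ be an asymptotically flat metric on $M=\R^3\setminus B_1$ with $R_g\ge0$, such that $\p M$ has induced metric $\gamma$ and mean curvature $H\le\eps$. Then the interior of $M$ contains a closed embedded minimal surface enclosing $\p M$. Moreover, $\p M$ is not outer-minimising.
\end{enumerate}
\end{introthm}

Thus the conjecture fails both for the no-horizon condition of \cite{AJ} and for the outer-minimising condition. The difficulty is that nothing is known about $g$ near $\p M$ except the sign of $R_g$, so no perturbation from $H=0$ is available. We first use capillary surfaces to prove that if $H$ is small and the least-area enclosure touches $\p M$, then $\p M$ is almost outer-minimising. We then rule this out, for a sphere with three long fingers, by running inverse mean curvature flow from an artificial collar behind $\p M$.

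\begin{rem}
Theorem \ref{thm-C} also excludes admissible extensions of $(\Sbb^2,\gamma,\eps,0,0)$ on $\R^3\setminus B_1$ with $\tr_gK=0$. Indeed, the DEC then gives $R_g\ge0$, and a minimal surface is enclosed by a generalised apparent horizon \cite{E10}. We do not decide whether this data has an admissible extension with $\tr_gK\not\equiv0$, nor whether every metric with $\lambda(\gamma,0)<0$ gives a counterexample.
\end{rem}

Section \ref{sec-prelim} fixes definitions and Section \ref{sec-class} records the constraint equations along a foliation. Theorems \ref{thm-A}, \ref{thm-B} and \ref{thm-C} are proved in Sections \ref{sec-ext}, \ref{sec-estimate} and \ref{sec-obstruction} respectively. The gluing lemma used in all three is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Asymptotically flat initial data sets}
All data are smooth. The energy and momentum densities of $(M^3,g,K)$ are
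\[
2\mu=R_g+(\tr_gK)^2-|K|^2,\qquad J=\dive_g(K-(\tr_gK)g).
\]
The DEC is the inequality $\mu\ge|J|$, and it is \emph{strict} if $\mu>|J|$. Asymptotic flatness means that $M$ has a single end, on which $g=\delta+o_2(|x|^{-1/2})$ and $K=o_1(|x|^{-3/2})$, and that $\mu,J\in L^1$.

The null expansions of a surface are $\theta_\pm=H\pm P$. The surface is \emph{strictly untrapped} if $\theta_\pm>0$, a MOTS if $\theta_+\equiv0$, and a \emph{generalised apparent horizon} if $H^2\equiv P^2$. Its Hawking mass is $\m_H=\frac{r_o}2\big(1-\frac1{16\pi}\int\theta_+\theta_-\big)$. On $\p M$ we use the normal pointing into $M$.

\subsection{The Bartnik mass}
Following \cite{MW}, an asymptotically flat initial data set inducing $D$ on its boundary is an \emph{admissible extension} if it satisfies the DEC and no generalised apparent horizon other than $\p M$ itself encloses $\p M$. The extensions that we build satisfy a stronger condition.

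\begin{defn}
An \emph{untrapped extension of mass $m$} is an initial data set on $[0,\infty)\times\Sigma$ such that the DEC holds, and is strict on the boundary; the leaves $\{t\}\times\Sigma$ with $t>0$ are strictly untrapped; and outside a compact set $K=0$ and $g$ is the spatial Schwarzschild metric of mass $m$.
\end{defn}

Such an extension is admissible. Indeed, a closed surface not contained in the boundary touches a leaf from inside at a maximum of $t$, and therefore has $H>|P|$ at that point.

\section{A class of foliated initial data sets}\label{sec-class}

Let $g=u^2dt^2+\gamma_t$ on $I\times\Sigma$, with $u$ a positive function, and denote $\p_t$ by a prime. The leaves have normal $\nu=u^{-1}\p_t$ and second fundamental form $A=\gamma'/2u$. We split $K$ into $q=K(\nu,\nu)$, $\omega$, and its tangential part $K^\top$, and we split $J$ similarly.

\begin{lem}\label{lem-constraints}
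With all operators taken on the leaves,
\begin{align}
u\,(\mu\pm J(\nu))&=L_\pm u-\theta_\pm'\pm uq\,\theta_\pm-\tfrac u2\left(\theta_+\theta_-+|A\pm K^\top|^2\right),\label{eq-normal}\\
u\,J^\top&=\omega'+uH\omega+\dive(uK^\top)-d(uq)-u\,dP.\label{eq-tang}
\end{align}
\end{lem}

\begin{proof}
The Gauss and Riccati equations give
\[
R_g=2\cK-2u^{-1}(\Delta u+H')-H^2-|A|^2,
\]
while $(\tr_gK)^2-|K|^2=2qP+P^2-|K^\top|^2-2|\omega|^2$. For any vector field $X$,
\[
J(X)=\dive_g(K(X,\cdot))-\tfrac12\langle K,\mathcal L_Xg\rangle-X(q+P).
\]
Taking $X$ tangential and independent of $t$ gives \eqref{eq-tang}. Taking $X=\nu$ and using $\nabla_\nu\nu=-\nabla\log u$ gives
\[
J(\nu)=\dive\omega+2\langle\omega,d\log u\rangle+qH-\langle A,K^\top\rangle-u^{-1}P',
\]
and \eqref{eq-normal} follows.
\end{proof}

A \emph{boost} by $f\in C^\infty(\Sigma)$ replaces $(\theta_\pm,\omega)$ by $(e^{\pm f}\theta_\pm,\omega+df)$. It replaces $L_\pm$ by $e^{\pm f}L_\pm e^{\mp f}$, and so preserves $\lambda$. The principal eigenvalue is simple, with positive eigenfunctions $u_\pm$ for $L_\pm$. After the boost by $\frac12\log(u_-/u_+)$, the function $\sqrt{u_+u_-}$ is a principal eigenfunction of both operators.

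\section{Non-time-symmetric extensions}\label{sec-ext}

\subsection{Gluing lemma}
For two sets of Bartnik data with the same metric, write $D_1\succ D_2$ if there is a function $f$ such that
\begin{equation}\label{eq-crease}
\Theta_\pm:=e^{\pm f}\theta_{1,\pm}-\theta_{2,\pm}>0,\qquad \Theta_+\Theta_->|\omega_1+df-\omega_2|^2 .
\end{equation}
This is the strict form of the crease condition of Kazaras, Khuri and Lin \cite{KKL}. In time-symmetry it holds if $H_1>H_2$. The next lemma smooths such a crease locally. Riemannian results of this kind appear in \cite{Miao,BMN,BH}, and related spacetime constructions in \cite{Lin,JW}.

\begin{lem}[Gluing lemma]\label{lem-glue}
Let $(g_i=dz^2+\gamma_{i,z},K_i)$, $i=1,2$, be initial data on $[0,a]\times\Sigma$ inducing $D_1\succ D_2$ at $z=0$. For small $\delta>0$ there is initial data $(g=dz^2+\gamma_z,K)$, equal to $(g_1,K_1)$ for $z\le\delta$ and to $(g_2,K_2)$ near $z=a$, with the following properties as $\delta\to0$.
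\begin{enumerate}
\item[(i)] Uniformly, $\mu-|J|\ge\min_i(\mu_i-|J_i|)-o(1)$ for $z\le2\delta$, and $\mu-|J|\ge\mu_2-|J_2|-o(1)$ for $z\ge2\delta$.
\item[(ii)] $\gamma_z\to\gamma_{2,z}$ uniformly together with its tangential derivatives, and smoothly away from $z=0$, while $\p_z\gamma_z$ stays bounded.
\item[(iii)] If all leaves of $(g_2,K_2)$ are strictly untrapped, then so are those of $(g,K)$.
\end{enumerate}
If $K_1=K_2=0$ and $H_1>H_2$, one can take $K=0$.
\end{lem}

Only the germ of $(g_1,K_1)$ at $z=0$ is used. By \eqref{eq-normal}, any Bartnik data is induced by a germ satisfying the strict DEC: it suffices to make $H'$ very negative.

By a \emph{collar} we mean initial data on $[0,1]\times\Sigma$ which satisfies the strict DEC and whose leaves with $t>0$ are strictly untrapped.

\begin{prop}\label{prop-attach}
Let $D_2$ be strictly untrapped with an untrapped extension of mass $m$, and let $D_1\succ D_2$. Then $D_1$ has an untrapped extension of mass $m$. So does the inner boundary of any collar whose outer boundary induces $D_1$.
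\end{prop}

\begin{proof}
Near a strictly untrapped boundary leaf we may assume that the foliation is equidistant. Indeed, write the leaves as graphs $z=Z(t,\cdot)$ in Gaussian coordinates, with $Z(0,\cdot)=0$ and $\p_tZ>c>0$. Replace $Z$ by $(1-\chi)ct+\chi Z$, where $\chi(t)$ increases from $0$ to $1$ on a short interval near $t=0$. The new graphs still foliate. They are $C^2$-close to the boundary, and hence strictly untrapped.

Now apply Lemma \ref{lem-glue}. For $(g_2,K_2)$ take the given extension, with $a$ so small that the strict DEC holds on $[0,a]\times\Sigma$. For $(g_1,K_1)$ take a germ satisfying the strict DEC, or a smooth continuation of the collar.
\end{proof}

\begin{lem}\label{lem-round}
Suppose that the outer boundary of a collar is round, with $H$ constant, $P=0$, $\omega=0$ and Hawking mass $m_1$. Then its inner boundary has an untrapped extension of any mass $m>m_1$.
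\end{lem}

\begin{proof}
Let $r_1>2m_1$ be the radius of the outer boundary. Choose a smooth non-decreasing function $\hat m(r)<r/2$ on $[r_1,\infty)$ with $\hat m(r_1)>m_1$, $\hat m'(r_1)>0$, and $\hat m=m$ for large $r$. Let $\gamma_*$ be the unit round metric. Then $(1-2\hat m/r)^{-1}dr^2+r^2\gamma_*$ has scalar curvature $4\hat m'/r^2$, and its boundary mean curvature lies in $(0,H)$. Apply Proposition \ref{prop-attach}.
\end{proof}

\subsection{Collar construction}
We follow the conformal path of \cite{MS}, carrying the one-form along.

\begin{lem}\label{lem-path}
If $\lambda(\gamma,\omega)\ge0$, there is a smooth path $(\gamma_s,\omega_s,u_s)$, $0\le s\le1$, such that:
\begin{enumerate}
\item[(i)] $\gamma_0=\gamma$, $\omega_0-\omega$ is exact, and the area form of $\gamma_s$ is independent of $s$;
\item[(ii)] $\gamma_1$ is round, $\omega_1=0$, and $u_1$ is constant;
\item[(iii)] $u_s>0$ and $L_\pm u_s=\lambda_su_s$, where $\lambda_s\ge cs$ for some $c>0$.
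\end{enumerate}
\end{lem}

\begin{proof}
By uniformisation, write $\gamma=e^{2w}\gamma_*$. Put $X=d\log u_+-\omega$. The equation $L_+u_+=\lambda u_+$ reads $\cK-\dive X-|X|^2=\lambda$, so
\[
1-\Delta_*w-\dive_*X-|X|_*^2\ge0 .
\]
For the pair $(e^{2(1-s)w}\gamma_*,-(1-s)X)$ it follows that
\[
e^{2(1-s)w}L_+1=1-(1-s)(\Delta_*w+\dive_*X)-(1-s)^2|X|_*^2\ge s.
\]
Integrating $L_+1$ against the positive eigenfunction of $L_-$ gives $\lambda_s\ge cs$. Rescale the metrics by constants to fix the total area. Then pull back both the metrics and the one-forms by diffeomorphisms that fix the area form, using Moser's argument. Finally, apply the boost described at the end of Section \ref{sec-class}. Suitably normalised principal eigenfunctions depend smoothly on $s$, and they are constant at $s=1$.
\end{proof}

\begin{prop}\label{prop-collar}
Let $D$ be strictly untrapped with $\lambda(\gamma,\omega)\ge0$, and let $m>r_o/2$. Then there is strictly untrapped data $D_2$ with $D\succ D_2$ which has an untrapped extension of mass $m$.
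\end{prop}

\begin{proof}
For positive constants $\Lambda,B,T$, consider
\[
g=T^2u_s^2\,ds^2+e^{\varrho(s)}\gamma_s,\qquad \varrho(0)=0,\qquad\varrho'=T^{-1}+Be^{-\Lambda Ts},
\]
and define $K$ by $q=0$, $K^\top=0$ and $\omega=\omega_s$. The leaves have $P=0$ and $H=\varrho'/(Tu_s)>0$. By Lemma \ref{lem-constraints}, $J(\nu)=0$ and
\[
\mu=e^{-\varrho}\lambda_s-\frac{H'}{Tu_s}-\frac{H^2+|A|^2}2,\qquad J^\top=\frac{\omega_s'+\varrho'\omega_s}{Tu_s}.
\]
Hence there are $c,C>0$, depending only on the path, such that whenever $T\ge1$ and $\varrho\le1$,
\[
T(\mu-|J|)\ge cTs+(c\Lambda-C)Be^{-\Lambda Ts}-C-\frac{C(1+B)^2}{T}.
\]
Fix $\Lambda$ with $c\Lambda\ge C+1$. Then fix $B$ such that $cy+Be^{-\Lambda y}\ge C+1$ for all $y\ge0$. As $T\to\infty$ we have $\varrho\to0$ and $H\to0$ uniformly, and the strict DEC holds for large $T$.

The Hawking mass of the outer boundary tends to $r_o/2$. So for large $T$, Lemma \ref{lem-round} gives an untrapped extension of mass $m$ of the inner boundary data $D_2=(\Sigma,\gamma,H_2,0,\omega_0)$. Since $\omega_0=\omega+df$ with $f$ independent of $T$, and $H_2\to0$, condition \eqref{eq-crease} holds for large $T$.
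\end{proof}

\subsection{Proof of Theorem \ref{thm-A}}
(i) If $H>|P|$, combine Propositions \ref{prop-collar} and \ref{prop-attach}. Otherwise $\lambda>0$. The compact sets $Z_\pm=\{\theta_\pm=0\}$ are disjoint because $H>0$, so there is a positive function $u$ equal to $u_\pm$ near $Z_\pm$. Let $(H_t,P_t,\omega_t)$ be affine in $t$ and equal to $(H,P,\omega)$ at $t=0$. Set
\[
g=u^2dt^2+\gamma_t,\quad \gamma_t=\exp\Big(u\int_0^tH_\tau\,d\tau\Big)\gamma,\quad K^\top=\tfrac12P_t\gamma_t,\quad q=0,
\]
and let $\omega_t$ be the mixed part of $K$. By Lemma \ref{lem-constraints}, we can choose $\theta_\pm'$ and $\omega'$ so that $\mu=\lambda/2$ and $J=0$ at $t=0$. On $Z_\pm$ we have $A\pm K^\top=0$, and so \eqref{eq-normal} gives $\theta_\pm'=\lambda u/2>0$ there.

For small $t_0$, the region $0\le t\le t_0$ is therefore a collar. By continuity, its outer boundary has positive principal eigenvalue and area radius less than $2m$. Propositions \ref{prop-collar} and \ref{prop-attach} complete the proof.

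(ii) Replacing $K$ by $-K$ if necessary, we may assume that $\theta_+\equiv0$. In any extension satisfying the DEC, move $\p M$ with normal speed $u_+$. By \eqref{eq-normal}, $\theta_+'\le\lambda u_+<0$, so nearby surfaces have $\theta_+<0$. Large coordinate spheres have $\theta_+>0$. By \cite{AM,E09}, a compact region with $\theta_+<0$ on its inner boundary and $\theta_+>0$ on its outer boundary contains a closed MOTS separating the two. This is a generalised apparent horizon enclosing $\p M$. \qed

\section{Estimating the Bartnik mass}\label{sec-estimate}

Suppose that $\cK>0$. Fix a path $\gamma(s)$, $0\le s\le 1$, of positively curved metrics with constant area form, from $\gamma$ to a round metric. As in \cite{MX,MW}, put
\[
\alpha=\tfrac14\max|\gamma'(s)|^2,\qquad\beta=\tfrac12r_o^2\min R_{\gamma(s)} .
\]

\begin{proof}[Proof of Theorem \ref{thm-B}]
Let $0<k_1<k$ and $x_1>x$. The boost by $f=-\operatorname{artanh}(P/H)$ turns $(\theta_\pm,\omega)$ into $(\cH,\omega_\cH)$. Hence
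\[
D\succ D_2:=(\Sigma,\gamma,2k_1/r_o,0,0).
\]
For $r_o\le r\le r_oe^{x_1}$, consider $K=0$ and
\[
g=\frac{dr^2}{V}+\frac{r^2}{r_o^2}\,\gamma\Big(\frac{\log(r/r_o)}{x_1}\Big),\qquad rV=k_1^2r_o+\kappa^2(r-r_o).
\]
Then $0<V\le\max\{k,\kappa\}^2$, the leaves have $H=2\sqrt V/r$, and the inner boundary induces $D_2$. Moreover,
\[
r^2R_g\ge2\beta-2(rV)'-\frac{\alpha V}{x_1^2}=2\beta-2\kappa^2-\frac{\alpha V}{x_1^2}>0 .
\]
So this is a collar, and its outer boundary is round with Hawking mass
\[
\tfrac{r_o}2\left(1-k_1^2+(1-\kappa^2)(e^{x_1}-1)\right).
\]
Apply Lemma \ref{lem-round} and Proposition \ref{prop-attach}, and let $k_1\to k$ and $x_1\to x$.
\end{proof}

\begin{rem}\label{rem-compare}
Let $H>|P|$ be constant and $\omega=0$, so that $k=r_o\cH/2$ and $\m_H=\frac{r_o}2(1-k^2)$. Put $y^2=\alpha\kappa^2/(\beta-\kappa^2)$. The two estimates of \cite{MW} require $y<1$ and read
\[
\m_B\le\m_H+\frac{r_o}2(1-\kappa^2)\frac{y}{\sqrt{1-y^2}},
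\]
with $\kappa=r_oH/2$ and $\kappa=k$ respectively. For the same $\kappa$, Theorem \ref{thm-B} replaces the last fraction by $e^{y/\sqrt2}-1$. This is strictly smaller for $0<y<1$, since the derivatives satisfy
\[
2^{-1/2}e^{y/\sqrt2}<e^{3y^2/2}\le(1-y^2)^{-3/2}.
\]
In the remaining case $H=|P|$, Theorem \ref{thm-A} gives $\m_B\le\m_H$.
\end{rem}

\section{An obstruction to horizon-free extensions}\label{sec-obstruction}

Throughout this section $M$ is diffeomorphic to $\R^3\setminus B_1$, the metric $g$ is asymptotically flat with $R_g\ge0$, and $\Sigma=\p M$. For a bounded set $E\subset M$ of finite perimeter, let $F$ be its reduced boundary in the interior of $M$, and let $U\subset\Sigma$ be its trace. Put
\[
v=|\Sigma\setminus U|,\qquad\cA(E)=|F|+v,\qquad\cA_0=\min_E\cA(E).
\]
Thus $\cA_0$ is the least area needed to enclose $\Sigma$, and $v$ is the area along which the enclosure $F\cup(\Sigma\setminus U)$ lies on $\Sigma$. The exterior of a large coordinate sphere is foliated by strictly mean convex spheres, and this confines all minimisation problems below to a compact set.

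\subsection{Detaching the least-area enclosure}
For $H=0$, the strong maximum principle says that a least-area enclosure is either $\Sigma$ or disjoint from it. The following quantitative version depends only on the boundary data.

\begin{prop}\label{prop-detach}
Given $a>\eta>0$ and $0<c\le1$, there is $\eps>0$ with the following property. Suppose that $|\Sigma|\le a$, that
\begin{equation}\label{eq-iso}
|\p U|^2\ge c\min\{|U|,|\Sigma\setminus U|\}\quad\text{for all smooth regions }U\subset\Sigma,
\end{equation}
and that $H\le\eps$ and $\cA_0\le|\Sigma|-\eta$. Then every minimiser of $\cA$ has $v=0$.
\end{prop}

The proof combines the stability inequality for capillary surfaces, as used by Li \cite{Li}, with a comparison argument in the spirit of isoperimetric profiles \cite{Bray}. For a compact surface $F$ with Gauss curvature $\cK_F$ and boundary geodesic curvature $k_g$, let
\[
Q(\phi)=\int_F\left(|\nabla\phi|^2+\cK_F\phi^2\right)+\int_{\p F}k_g\phi^2 .
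\]
We need a test function of the kind used by Pogorelov \cite{Pog}.

\begin{lem}\label{lem-test}
If $F$ is connected and its boundary has length $\ell>0$, then there is a Lipschitz function $\phi$ with $\phi=1$ on $\p F$ and $Q(\phi)\le\min\{2\pi,\ell^2/|F|\}$.
\end{lem}

\begin{proof}
By Gauss--Bonnet, $Q(1)=2\pi\chi(F)\le2\pi$. For the other bound, let $d$ be the distance to $\p F$, let $\rho=\max d$, and let $l(s)$ be the length of $\{d=s\}$. The Fiala--Hartman inequality (\cite{Har}, \cite[Chapter 4]{SST}) states that, as distributions on $(0,\rho)$,
\[
l'(s)\le\int_{\{d>s\}}\cK_F-2\pi\chi(F).
\]
Take $\phi=1-d/\rho$. Since $1-\phi^2=\int_0^d2\rho^{-2}(\rho-s)\,ds$, Gauss--Bonnet and an integration by parts give
\begin{align*}
Q(\phi)&=\frac{|F|}{\rho^2}+\int_0^\rho\frac{2(\rho-s)}{\rho^2}\Big(2\pi\chi(F)-\int_{\{d>s\}}\cK_F\Big)ds\\
&\le\frac{|F|}{\rho^2}+\frac{2\ell}\rho-\frac{2|F|}{\rho^2}\le\frac{\ell^2}{|F|}.\qedhere
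\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-detach}]
Suppose that some minimiser $E_*$ has $v>0$. In particular $\cA_0>0$. Put $c_1=c\eta/(2a)$ and define an angle
\[
\psi(s)=4\eps\sqrt{s/c_1}\,\exp\Big(\frac{2\pi s}{c_1\cA_0}\Big)\qquad(0\le s\le2\cA_0),
\]
extended as a constant for $s\ge2\cA_0$. On $(0,2\cA_0)$ it satisfies
\begin{equation}\label{eq-super}
\psi'(s)>\frac{2\pi}{c_1\cA_0}\psi(s)+\frac{\eps}{\sqrt{c_1s}} .
\end{equation}
We have $\psi\le4\eps\sqrt{2a/c_1}\,e^{4\pi/c_1}$, whatever the value of $\cA_0$. So we may choose $\eps=\eps(a,c,\eta)$ such that $\psi<\pi/2$ and $\cos\psi\ge1-\eta/(2a)>1/2$.

\emph{Step 1: a capillary minimiser.} Consider
\[
\mathcal F(E)=|F|+G(v),\qquad G(v)=\int_0^v\cos\psi(s)\,ds .
\]
Since $G$ is concave, it is the minimum of its tangent lines, whose slopes lie in $(0,1]$. The capillary energies $|F|+\sigma v$ with $0\le\sigma\le1$ are lower semicontinuous. Hence so is $\mathcal F$, and it has a minimiser $E$. From now on $F$, $U$ and $v$ refer to $E$.

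We have $\mathcal F(E)\le\mathcal F(E_*)<\cA_0$. This forces $v>0$, since otherwise $\mathcal F(E)=\cA(E)$. It also gives $(1-\eta/(2a))v<\cA_0\le|\Sigma|-\eta$. Thus
\begin{equation}\label{eq-range}
0<v<2\cA_0,\qquad|U|\ge\eta/2 .
\end{equation}

Write $\psi$ and $\psi'$ for their values at $v$. As $G$ lies below its tangent line at $v$, the set $E$ also minimises the capillary energy with constant angle $\psi\in(0,\pi/2)$. In dimension three such minimisers are smooth up to the boundary (\cite{Tay}, \cite[Theorem 1.1]{CEL}). So $F$ is a compact embedded minimal surface meeting $\Sigma$ at angle $\psi$ along $\p F=\p U$.

For a variation with normal speed $\phi$, the second variation of the capillary energy is (\cite{RS}, combined with the Gauss equation as in \cite{Li})
\[
Q(\phi)-\frac12\int_F(R_g+|A_F|^2)\phi^2+\frac1{\sin\psi}\int_{\p F}H\phi^2 .
\]
Here $H$ is the mean curvature of $\Sigma$ with respect to the normal pointing into $M$. The first variation of $v$ is $-(\sin\psi)^{-1}\int_{\p F}\phi$, and $G''(v)=-\psi'\sin\psi$. Minimality of $E$ for $\mathcal F$ therefore gives
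\begin{equation}\label{eq-stab}
\psi'\Big(\int_{\p F}\phi\Big)^2\le\sin\psi\;Q(\phi)+\eps\int_{\p F}\phi^2
\end{equation}
for smooth $\phi$, and by approximation for Lipschitz $\phi$.

\emph{Step 2: topology.} Filling in a bounded component of $M\setminus\overline E$ would decrease $|F|$ and would not increase $v$. So $M\setminus\overline E$ is connected. Let $E_j$ be the components of $E$, with corresponding $F_j$ and $U_j$. Each $F_j$ is connected: otherwise some loop would cross a component of $F_j$ exactly once, whereas $M$ is simply connected. Comparing $E$ with $E\setminus E_j$ gives $|F_j|\le|U_j|$. In particular $U_j\neq\emptyset$, and $U_j\ne\Sigma$ as $v>0$. Hence $\ell_j:=|\p F_j|=|\p U_j|>0$.

\emph{Step 3: test functions.} We claim that
\begin{equation}\label{eq-sub}
\psi'\le\frac{2\pi}{c_1\cA_0}\psi+\frac\eps{\sqrt{c_1v}},
\end{equation}
which contradicts \eqref{eq-super} and \eqref{eq-range}.

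Suppose first that some $U_j$, say $U_1$, has area at least $|\Sigma|/2$. By \eqref{eq-iso},
\[
\ell_1^2\ge c\Big(v+\sum_{j\ne1}|U_j|\Big)\ge c\,(\cA(E)-|F_1|)\ge c\,(\cA_0-|F_1|).
\]
So $\ell_1^2\ge cv$, and either $|F_1|\ge\cA_0/2$ or $\ell_1^2\ge c\cA_0/2$. Let $\phi$ be the function of Lemma \ref{lem-test} on $F_1$, and zero on the other components. In both cases $Q(\phi)/\ell_1^2\le4\pi/(c\cA_0)$. Since $c_1\le c/2$, inequality \eqref{eq-stab} gives \eqref{eq-sub}.

Otherwise, \eqref{eq-iso} and \eqref{eq-range} give
\[
S:=\sum\ell_j^2\ge c|U|\ge c_1a\ge c_1\max\{\cA_0,v\}.
\]
Take $\phi=\ell_j$ on $F_j$. Then $\int_{\p F}\phi=S$, $Q(\phi)\le2\pi S$, and $\int_{\p F}\phi^2=\sum\ell_j^3\le S^{3/2}$. Again \eqref{eq-stab} gives \eqref{eq-sub}.
\end{proof}

\subsection{A sphere with three fingers}
Take the unit ball in $\R^3$ and attach three disjoint fingers, keeping the boundary smooth and strictly mean convex. Each finger consists of a neck, a round cylinder of length $L$, and a convex cap. The necks and caps do not depend on $L$.

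For the necks, recall that a rotationally symmetric graph with slope angle $\vartheta(r)$ has mean curvature $(r\sin\vartheta)'/r$. On the unit sphere $r\sin\vartheta=r^2$. Continuing this function towards the axis with small positive derivative, we reach a mean convex waist where $\vartheta=\pi/2$. Straightening the profile curve there into a cylinder preserves mean convexity.

Let $\gamma$ be the induced metric on the boundary $\Sigma$. Let $b=\cK$ on the cylinders and caps, and $b=0$ elsewhere. Let $\xi:\Sigma\to[0,1]$ equal $1$ on the caps and $0$ off the cylinders and caps, interpolating along the cylinders by a fixed cut-off function rescaled to length $L$. Then $b\ge0$ is smooth, and
\begin{equation}\label{eq-b}
\int_\Sigma b=6\pi,\qquad b=\cK\text{ on }\{\xi>0\},\qquad\xi=1\text{ on }\{b>0\}.
\end{equation}
We have $|\Sigma|=O(L)$, $\int|\nabla\xi|^2=O(L^{-1})$ and $\int(\Delta\xi)^2=O(L^{-3})$. We fix $L$ so large that
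\begin{equation}\label{eq-xi}
\int_\Sigma|\nabla\xi|^2\le\frac14,\qquad|\Sigma|\int_\Sigma(\Delta\xi)^2\le\frac1{20}.
\end{equation}

\begin{prop}\label{prop-deficit}
There is $\tau>0$, depending only on $\gamma$, such that if $g$ induces $\gamma$ on $\p M$ and $H<\tau^3$, then $\cA_0<|\Sigma|-\tau^3$.
\end{prop}

We use the following results of Huisken and Ilmanen \cite[Sections 1, 3, 4 and 5]{HI}, which need no sign condition on the scalar curvature. Let $N\cong\R^3$ be asymptotically flat, and let $E_0\subset N$ be bounded and open with smooth connected boundary. Weak inverse mean curvature flow gives bounded open sets $E_t\supset E_0$, $t>0$, with connected $C^1$ boundaries $N_t$ and $|N_t|\le e^t|\p E_0|$. The boundary $N_0$ of the minimising hull of $E_0$ satisfies $\int_{N_0}H^2\le\int_{\p E_0}\max\{H,0\}^2$. Finally, the Geroch monotonicity formula gives, for $T>0$,
\begin{equation}\label{eq-geroch}
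16\pi e^{T/2}\ge16\pi-\int_{N_0}H^2+\int_0^Te^{t/2}\int_{N_t}R\;dt .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-deficit}]
Suppose that $H<\tau^3$ and $\cA_0\ge|\Sigma|-\tau^3$. Constants in $O(\cdot)$ will depend only on $\gamma$, and not on $g$.

\emph{Step 1: a collar behind $\Sigma$.} Attach $[0,2\tau]\times\Sigma$ to $M$ along $z=0$, with $z$ increasing away from $M$, and give it the metric
\[
g_2=dz^2+e^{\varrho}\gamma,\qquad\varrho=-\tau^3z-\frac b{20}z(2\tau-z).
\]
Let $W=e^{-\varrho}$ on $[0,2\tau]\times\Sigma$ and $W=1$ on $M$. Then $W-1\le b\tau^2/20+O(\tau^4)$. Over $\{\xi>0\}$ we have, by \eqref{eq-b},
\[
R_{g_2}=e^{-\varrho}(2\cK-\Delta\varrho)-2\varrho_{zz}-\tfrac32\varrho_z^2=\tfrac95b+O(\tau^2).
\]
Consequently
\begin{equation}\label{eq-RW}
R\ge36\tau^{-2}(W-1)-O(\tau^2)\quad\text{on }M\cup\{0\le z\le\tau\xi\}.
\end{equation}

Let $g_1$ be a smooth continuation of $g$ across $\Sigma$. With respect to $\p_z$, the mean curvatures of $\Sigma$ satisfy $H_1=-H>-\tau^3\ge H_2$. So Lemma \ref{lem-glue} smooths the metric, leaving $M$ unchanged. Since $W$ is continuous, \eqref{eq-RW} persists for small $\delta$. Cap off $\{z=2\tau\}$ by a ball with any smooth continuation of the metric, and call the result $N$. Let $E_0$ be the union of this ball and $\{z>\tau\xi\}$. Then \eqref{eq-RW} holds on $N\setminus E_0$.

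\emph{Step 2: the initial surface.} For the metric $g_2$, by \eqref{eq-b}, the graph $\p E_0=\{z=\tau\xi\}$ has mean curvature $\tau\Delta\xi+O(\tau^3)$ and area
\[
|\Sigma|-\frac{\tau^2}{20}\int b+\frac{\tau^2}2\int|\nabla\xi|^2+O(\tau^4).
\]
Now let $\delta\to0$. By Lemma \ref{lem-glue}(ii), the mean curvature of $\p E_0$ in $N$ stays bounded, and on $\{\xi>0\}$ it converges pointwise to its value for $g_2$. Almost everywhere on $\{\xi=0\}$ it equals $H<\tau^3$. So for small $\delta$, \eqref{eq-xi} gives
\begin{equation}\label{eq-initial}
|\p E_0|\le|\Sigma|-\Big(\frac{3\pi}{10}-\frac18\Big)\tau^2+O(\tau^4),\qquad\int_{N_0}H^2\le\frac{\tau^2}{20|\Sigma|}+O(\tau^4).
\end{equation}

\emph{Step 3: enclosures of small area see much scalar curvature.} Let $E\supset E_0$ be bounded and open with $C^1$ boundary. For each $y\in\Sigma\setminus E$, the segment $[0,2\tau]\times\{y\}$ meets $\p E$. The projection of $([0,2\tau]\times\Sigma,g_2)$ to $\Sigma$ increases areas by a factor of at most $W$. Hence, for the metric before smoothing,
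\[
\int_{\p E}W\ge|\p E\cap\operatorname{int}M|+|\Sigma\setminus E|\ge\cA(E\cap M)\ge\cA_0 .
\]
The smoothed metrics converge uniformly, so for small $\delta$ we have $\int_{\p E}W\ge|\Sigma|-2\tau^3$ in $N$, for all such $E$.

Put $T=\tau^2/(50|\Sigma|)$. For $t\le T$ we have $|N_t|\le|\p E_0|+\tau^2/50+O(\tau^4)$. So \eqref{eq-RW} and \eqref{eq-initial} give
\[
\int_{N_t}R\ge36\Big(\frac{3\pi}{10}-\frac18-\frac1{50}\Big)-O(\tau)\ge9\pi
\]
for small $\tau$, because $10.8\pi-5.22>9\pi$. By \eqref{eq-geroch},
\[
\int_{N_0}H^2\ge2\pi(e^{T/2}-1)\ge\pi T=\frac{\pi\tau^2}{50|\Sigma|}.
\]
As $\pi/50>1/20$, this contradicts \eqref{eq-initial} once $\tau$ is small in terms of $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-C}}
Let $\gamma$ and $\tau$ be as above, and let $c\le1$ satisfy \eqref{eq-iso} for $\gamma$. Let $\eps_1$ be the constant of Proposition \ref{prop-detach} for the parameters $a=2|\Sigma|$, $\eta=\tau^3/2$ and $c/2$. Take $0<\eps<\min\{\eps_1,\tau^3\}$.

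(ii) By Proposition \ref{prop-deficit}, $\cA_0<|\Sigma|-\tau^3$, so $\p M$ is not outer-minimising. Let $M_\sigma$ be the set of points at distance at least $\sigma$ from $\p M$. As $\sigma\to0$, it is diffeomorphic to $M$ by maps that converge smoothly to the identity and equal it outside a fixed compact set. So $M_\sigma$ satisfies the hypotheses of Proposition \ref{prop-detach} for small $\sigma>0$.

A least-area enclosure of $\p M_\sigma$ is an embedded $C^{1,1}$ surface, and is minimal away from its contact set with $\p M_\sigma$ \cite[Theorem 1.3]{HI}. By Proposition \ref{prop-detach} the contact set has zero area. Thus the mean curvature vanishes almost everywhere, and the enclosure is a smooth minimal surface. It lies in the interior of $M$ and encloses $\p M$.

(i) Let $\Omega\subset\R^3$ be the ball with three fingers, and solve $\Delta w=-1$ in $\Omega$ with $w=0$ on $\p\Omega$. For small $\sigma>0$, multiplying the Euclidean metric by $(1+\sigma w)^4$ gives positive scalar curvature, boundary metric $\gamma$, and outward mean curvature $H_\Omega>0$. Decrease $\eps$ so that $\eps<\min H_\Omega$. Apply Lemma \ref{lem-glue}, with $z$ the distance to $\p\Omega$, with $g_2$ this metric, and with $g_1$ a germ of positive scalar curvature having $H_1=-\eps>-H_\Omega=H_2$. The resulting metric on $\Omega$ has the required properties. \qed

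\appendix

\section{Proof of the gluing lemma}\label{app}

Let $\gamma=\gamma_{1,0}=\gamma_{2,0}$, and let $f$ and $\Theta_\pm$ be as in \eqref{eq-crease}. For $0\le\sigma\le1$ define functions $\hat H(\sigma)$ and $\hat P(\sigma)$ on $\Sigma$ by
\[
\hat H\pm\hat P=\hat\theta_\pm(\sigma):=e^{\pm(\sigma-1)f}\left(\theta_{2,\pm}+(1-\sigma)\Theta_\pm\right).
\]
They interpolate between the boundary values $(H_1,P_1)$ and $(H_2,P_2)$. Hence
\[
e_H(\sigma)=\hat H(\sigma)-(1-\sigma)H_1-\sigma H_2,\qquad e_P(\sigma)=\hat P(\sigma)-(1-\sigma)P_1-\sigma P_2
\]
vanish at $\sigma=0$ and $\sigma=1$.

Fix a smooth function $\zeta_0$ with $\zeta_0=0$ on $(-\infty,1]$, $\zeta_0=1$ on $[2,\infty)$, and $\zeta_0'>0$ on $(1,2)$. Put $\zeta(z)=\zeta_0(z/\delta)$. Fix also a cut-off function $\chi(z)$, independent of $\delta$, equal to $1$ near $0$ and to $0$ near $a$. With primes denoting $\p_z$, define
\begin{align*}
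\gamma_z&=\gamma_{2,z}+\chi(z)\int_0^z\Big((1-\zeta)(\gamma_1'-\gamma_2')+e_H(\zeta)\gamma\Big),\\
K&=(1-\zeta)K_1+\zeta K_2+\tfrac12e_P(\zeta)\gamma+f\zeta'\,dz^2 .
\end{align*}
This equals $(g_1,K_1)$ for $z\le\delta$ and $(g_2,K_2)$ near $z=a$. The integrand is bounded, with all tangential derivatives, and it vanishes for $z\ge2\delta$. So on $z\ge2\delta$ the data is $O(\delta)$-close to $(g_2,K_2)$ in every $C^k$ norm. This proves (ii), and proves (i) and (iii) outside $[\delta,2\delta]$.

On $[\delta,2\delta]$ we have $\gamma_z=\gamma+O(\delta)$ and
\[
\gamma_z'=(1-\zeta)\gamma_1'+\zeta\gamma_2'+e_H(\zeta)\gamma .
\]
Thus $\theta_\pm=\hat\theta_\pm(\zeta)+O(\delta)$, which proves (iii). Now use Lemma \ref{lem-constraints} with $u=1$. Its formulas are affine in $q$, $\theta_\pm'$ and $\omega'$, which are the only unbounded quantities. Collecting the terms containing $\zeta'$, we find
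\[
(\mu,J)=\zeta'\big((\hat\mu,\hat J)+O(\delta)\big)+\mathcal R(\zeta)+O(\delta).
\]
Here $\mathcal R(\sigma)$ is smooth on $[0,1]\times\Sigma$ and independent of $\delta$, and $\mathcal R(0)$ and $\mathcal R(1)$ are the boundary values of $(\mu_1,J_1)$ and $(\mu_2,J_2)$. The leading term is given by
\[
\hat\mu\pm\hat J(\nu)=-\p_\sigma\hat\theta_\pm\pm f\hat\theta_\pm=e^{\pm(\zeta-1)f}\Theta_\pm,\qquad\hat J^\top=\omega_2-\omega_1-df .
\]
By \eqref{eq-crease}, $\hat\mu-|\hat J|\ge2c$ for some constant $c>0$. Writing $\mathcal R=(\mathcal R_\mu,\mathcal R_J)$, the triangle inequality gives, for small $\delta$,
\[
\mu-|J|\ge c\,\zeta'+\mathcal R_\mu(\zeta)-|\mathcal R_J(\zeta)|-O(\delta).
\]
Fix a small $\sigma_0>0$. Where $\sigma_0\le\zeta\le1-\sigma_0$, we have $\zeta'\ge c(\sigma_0)/\delta$ with $c(\sigma_0)>0$, so the right-hand side tends to $+\infty$ uniformly as $\delta\to0$. Elsewhere it is at least $\min_i(\mu_i-|J_i|)-O(\sigma_0+\delta)$. Since $\sigma_0$ is arbitrary, this proves (i).

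Finally, if $K_1=K_2=0$ and $H_1>H_2$, we take $f=0$, and then $K=0$. \qed

\end{document}
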